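# Almost sure controllability in polynomial time for the bilinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mason and Sigalotti proved that the bilinear Schrödinger equation is approximately controllable for generic potentials. Their theorem gives no information on the control time. We show that, on every bounded Lipschitz domain of $\mathbf R^d$ and for almost every potential, any unitary transformation of the first $N$ energy levels can be performed with error $\varepsilon$ in a time polynomial in $N$ and $\log(1/\varepsilon)$. One scalar control of arbitrarily small amplitude suffices, and only one of the two potentials needs to be random. The proof combines almost sure Diophantine estimates for eigenvalues and matrix elements with a construction of controls whose leakage to high energies is exponentially small.

## 1 Introduction

We study the equation
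$$i\partial_t\psi=(-\Delta+V(x)+u(t)W(x))\psi,\qquad u(t)\in[0,\delta],\tag{1}$$
with Dirichlet conditions on a bounded connected Lipschitz open set $\Omega\subset\mathbf R^d$, $d\ge1$. The potentials $V,W$ are real and bounded, and $\delta>0$ is arbitrary.

Equation (1) is not exactly controllable in $L^2$ [3], although in dimension one exact controllability can hold in suitable Sobolev spaces [5]. In any dimension, approximate controllability follows if the spectrum of $-\Delta+V$ is non-resonant and enough matrix elements of $W$ are nonzero [12, 23, 8]. Mason and Sigalotti [22] showed that conditions of this kind are Baire generic with respect to either potential, the other being fixed. See also [24].

These results do not say how long the control takes. Averaging estimates [11] bound the time in terms of small divisors and matrix elements, but genericity only shows that these numbers do not vanish. Explicit times are available in dimension one [16], and the relation between the time and the size of the control is among the problems listed in [9]. Small-time results such as [6] use several controls of unbounded amplitude. Recent estimates concern finite-dimensional random systems with unbounded controls [13] and models of bosonic gates [25]. To our knowledge, no general bound polynomial in the number of levels was known for (1) when $d\ge2$.

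Our aim is to prove such a bound. Let $\mathbf U_u(T)$ be the propagator of (1) and $\mathcal E_N$ the span of the first $N$ eigenfunctions of $-\Delta+V$. Admissible random potentials are defined in Section 2.3. They are Fourier series with independent coefficients and can have any prescribed finite smoothness.

**Theorem 1.1.** *Let $\delta>0$, let $V_0,W_0\in L^\infty(\Omega)$, and let $\xi$ be an admissible random potential. Assume one of the following.*

*(i) $V=V_0+\xi$ and $W=W_0$, where $W$ is smooth near $\overline\Omega$ and, for some $C,\beta>0$,*
$$|\{x\in\Omega:\ |\nabla W(x)|<t\}|\le Ct^\beta\qquad(t>0).\tag{2}$$

*(ii) $V=V_0$ and $W=W_0+\xi$.*

*Then there is a non-random exponent $\kappa$ such that, almost surely, the following holds for some $C>0$. For all $N\ge2$ and $0<\varepsilon<1/3$, every unitary map $G$ of $\mathcal E_N$, and every*
$$T\ge C\,\big(N\log(1/\varepsilon)\big)^{\kappa},$$
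*there is a piecewise constant $u:[0,T]\to[0,\delta]$ such that*
$$\|\mathbf U_u(T)\psi-G\psi\|\le\varepsilon\|\psi\|\qquad\text{for all }\psi\in\mathcal E_N .$$

The error is measured in $L^2(\Omega)$, so it includes the leakage to all higher levels. Condition (2) holds for the dipole $W=x_1$, for Morse functions, and for non-constant functions analytic near $\overline\Omega$. In case (ii), the spectrum of $-\Delta+V$ may be degenerate. For Lipschitz $W$, the time must grow at least like $N^{1/d}$ (Proposition 5.4).

Along the way we prove that the spectrum is almost surely Diophantine to every order (Theorem 3.1). This is a quantitative form of Albert's theorem [2] and of [22, Proposition 3.2]. Related estimates for multiplicative potentials are known in dimension one [4, 7], where Sturm–Liouville asymptotics are available. Level spacing at low energy for continuum alloy models is studied in [15].

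In [22], a spectral property is established for one distant potential and then propagated by analyticity. That argument gives no rate at high energy. We use analytic propagation only in a ball of polynomially small radius, and replace the distant potential by rapidly oscillating perturbations, in the spirit of Henry [18]. The controls are built from three known devices: averaging [8, 11], complex translation of time, familiar from adiabatic theory [20], and a topological correction of finitely many coordinates [1, 10].

Section 2 states a deterministic condition for controllability in polynomial time. Sections 3 and 4 prove that it holds almost surely. Section 5 constructs the controls, and Section 6 discusses the limits of the method.

## 2 Mathematical framework

### 2.1 Notation and a sufficient condition

Write $H_V=-\Delta+V$. Let $\lambda_1(V)\le\lambda_2(V)\le\cdots$ be its eigenvalues and $(\phi_j(V))$ a real orthonormal eigenbasis with $\phi_1>0$. Let $P_N$ be the orthogonal projection onto $\mathcal E_N$. Comparison with cubes gives
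$$cj^{2/d}-\|V\|_\infty\le\lambda_j(V)\le Cj^{2/d}+\|V\|_\infty.\tag{3}$$
The propagator is defined for every integrable control. For real controls, Duhamel's formula gives
$$\|\mathbf U_u(T)-\mathbf U_{\tilde u}(T)\|\le\|W\|_\infty\|u-\tilde u\|_{L^1}.\tag{4}$$
It therefore suffices to construct measurable controls with values in $[0,\delta]$.

**Definition 2.1.** The pair $(V,W)$ is *$\tau$-fit for control* if, for some $c>0$ and all $k\ge2$, the eigenpairs of $H_V$ satisfy
$$|\lambda_k-\lambda_1-\lambda_l+\lambda_m|\ge c\max(k,l,m)^{-\tau}\quad\text{whenever }(l,m)\ne(k,1),\tag{5}$$
$$\Big|\int_\Omega W\phi_1\phi_k\Big|\ge ck^{-\tau}.\tag{6}$$

These are quantitative versions of Nersesyan's conditions [23], which are discussed in [22, Remark 4.7].

**Theorem 2.2.** *Suppose that $(V+u_0W,W)$ is $\tau$-fit for control for some $u_0\in(0,\delta)$. Then the conclusion of Theorem 1.1 holds for $(V,W)$, with $\kappa$ depending only on $\tau$ and $d$.*

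The proof is given in Section 5.

### 2.2 Basic facts

Choose $\ell$ with $\overline\Omega\subset(-\pi\ell,\pi\ell)^d$. The functions
$$e_m(x)=\cos(m\cdot x/\ell-\pi/4),\qquad m\in\mathbf Z^d,$$
form a real orthogonal basis on the corresponding torus. Put $|m|=\max_i|m_i|$. We measure bounded potentials also in the form norm
$$\|A\|_*=\sup\Big\{\Big|\int_\Omega Afh\Big|:\ f,h\in H^1_0(\Omega),\ \|f\|_{H^1},\|h\|_{H^1}\le1\Big\}\le\|A\|_\infty .$$

**Lemma 2.3.** *For real $A\in L^\infty(\Omega)$ and $L\in\mathbf N$, there is $A_L=\sum_{|m|\le L}a_me_m$ such that*
$$\|A_L\|_\infty\le\|A\|_\infty,\qquad |a_m|\le2\|A\|_\infty,\qquad\|A-A_L\|_*\le CL^{-1/2}\|A\|_\infty .$$

*Proof.* Extend $A$ by zero to the torus and convolve it with the product Fejér kernel $K_L$. The first two bounds are immediate. For the third,
$$\Big|\int(A-A_L)fh\Big|\le\|A\|_\infty\|fh-K_L*(fh)\|_{L^1}\le\|A\|_\infty\|\nabla(fh)\|_{L^1}\int|y|K_L(y)\,dy,$$
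and the last integral is $O(L^{-1/2})$. ∎

Fix a bound $V_{\max}$. Call $(V,n,Q)$ *regular* if $\|V\|_\infty\le V_{\max}$, $Q\ge\max(n,2)$ is an integer, and
$$\lambda_{j+1}(V)-\lambda_j(V)\ge1/Q\qquad(j\le n).$$
Let $\mathcal G_j$ denote the reduced resolvent, equal to $(H_V-\lambda_j)^{-1}$ on $\phi_j^\perp$ and to zero on $\phi_j$. Until the end of Section 4, the letter $p$ denotes exponents that depend only on the fixed data and may change from line to line.

**Lemma 2.4.** *There is $p_0$ with the following property. If $(V,n,Q)$ is regular and $j\le n$, then*
$$\lambda_j(V+A),\qquad \phi_j(V+A)\in H^1_0,\qquad\mathcal G_j(V+A):H^{-1}\to H^1_0$$
*extend holomorphically to the complex potentials $A\in L^\infty$ with $\|A\|_*<Q^{-p_0}$, and are bounded there by $Q^{p_0}$. For real $A$ in this ball, the first $n$ gaps are at least $1/(2Q)$.*

*Proof.* By (3), the resolvent of $H_V$ has norm at most $Q^p$ from $H^{-1}$ to $H^1_0$ on the circle $|z-\lambda_j|=1/(2Q)$. Expand the perturbed resolvent in a Neumann series. The spectral projection and the reduced resolvent are contour integrals of it [21, Chapter VII], and the eigenfunction is normalized by $\int\phi_j^2=1$. The last assertion follows from the min–max principle. ∎

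The first derivatives are
$$D\lambda_j(A)=\int A\phi_j^2,\qquad D\phi_j(A)=-\mathcal G_j(A\phi_j).\tag{7}$$

Let $\Omega_\rho=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)>\rho\}$, $0<\rho\le1$. For $f\in H^1_0(\Omega)$, the Hardy and Nash inequalities give
$$\|f\|_{L^2(\Omega\setminus\Omega_\rho)}\le C\rho\|f\|_{H^1},\qquad\|f\|_{L^2}\le C\|f\|_{L^1}^{2/(d+2)}\|f\|_{H^1}^{d/(d+2)}.\tag{8}$$
Moreover, uniformly for $\|V\|_\infty\le V_{\max}$,
$$\phi_1(V)\ge c\rho^{C}\quad\text{on }\Omega_\rho.\tag{9}$$
Indeed, by (8), half of the mass of $\phi_1$ lies in a fixed compact subset of $\Omega$. Since $\Omega$ is Lipschitz, any point of $\Omega_\rho$ is joined to that set by a Harnack chain of $O(1+\log(1/\rho))$ balls. Harnack's inequality [17, Theorem 8.20] then gives (9).

### 2.3 Genericity: measures and definitions

**Definition 2.5.** An *admissible random potential* is a series $\xi=\sum_mX_me_m$ with independent real coefficients such that:

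- $\sum_m\|X_m\|_{L^\infty}<\infty$;
- $X_m$ has a density bounded by $C(1+|m|)^{s}$, for some fixed $C$ and $s$.

For example, let $X_m$ be uniform on $[-a_m,a_m]$, with $a_m=(1+|m|)^{-r-d-1}$. Then the law of $\xi$ has compact support in $C^r(\overline\Omega)$. Since $V_0$ and $W_0$ are arbitrary, our almost sure statements hold on *prevalent* sets, in the sense of [19], of $L^\infty(\Omega)$ and of $C^r(\overline\Omega)$ for every finite $r$.

## 3 The spectrum is almost surely Diophantine

Throughout this section $V_0\in L^\infty(\Omega)$ and $\xi$ is admissible. We take $V_{\max}$ to be a deterministic bound for $\|V_0+\xi\|_\infty$.

**Theorem 3.1.** *For every $K$ there is $\tau_K$ such that, almost surely, for some $c>0$,*
$$\Big|\sum_{j=1}^nq_j\lambda_j(V_0+\xi)\Big|\ge cn^{-\tau_K}$$
*for every $n$ and every nonzero $q\in\mathbf Z^n$ with at most $K$ nonzero entries and $\max|q_j|\le n$.*

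### 3.1 Gaps

**Proposition 3.2.** *For $V=V_0+\xi$, all $j\ge1$ and all $\eta>0$,*
$$\mathbf P\big(\lambda_{j+1}(V)-\lambda_j(V)<\eta\big)\le Cj^{p}\eta .$$

*Proof.* By Ky Fan's principle, $\Lambda(V)=\lambda_1+\dots+\lambda_j$ is the minimum of $\operatorname{tr}(PH_V)$ over orthogonal projections $P$ of rank $j$. Hence $\Lambda$ is concave in $V$. We show that a small gap forces a large second difference of $\Lambda$.

For real $A$, the distance between the two eigenvalues of the compression of $A$ to $\operatorname{span}(\phi_j,\phi_{j+1})$ is
$$\operatorname{sp}(A)=\Big|\int A\,(\phi_j+i\phi_{j+1})^2\Big|.$$
The function $(\phi_j+i\phi_{j+1})^2$ has $L^1$ norm $2$. Taking for $A$ the sign of its real or imaginary part gives $\operatorname{sp}(A)\ge1$. By Lemma 2.3 and (3), $\operatorname{sp}(A_L)\ge1/2$ for a deterministic $L\le Cj^{4/d}$. Thus $\operatorname{sp}(e_m)\ge\gamma:=cL^{-d}$ for some $|m|\le L$.

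Suppose that $\lambda_{j+1}-\lambda_j<\eta$. Test $\Lambda(V\pm te_m)$ with the projections onto $\mathcal E_{j-1}\oplus\mathbf Cf_\pm$, where $f_+$ and $f_-$ are the lower and upper eigenvectors of the compression of $e_m$. For $t=3\eta/\gamma$ we obtain
$$2\Lambda(V)-\Lambda(V+te_m)-\Lambda(V-te_m)\ge t\gamma-2\eta=\eta.\tag{10}$$

Now fix $m$ and condition on all coefficients except $X_m$. As a function of $X_m\in\mathbf R$, $\Lambda$ is concave and $j$-Lipschitz, so its second derivative is a negative measure of mass at most $2j$. The left side of (10) is therefore nonnegative, with integral over $\mathbf R$ at most $2jt^2$. By Markov's inequality, (10) has probability at most $C(1+|m|)^sj\eta/\gamma^2$. Sum over $|m|\le L$. ∎

By the Borel–Cantelli lemma, there is an integer $p_1\ge 1$ such that, almost surely,
$$(V_0+\xi,\ n,\ n^{p_1})\text{ is regular for all large }n.\tag{11}$$

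### 3.2 From derivatives to probabilities

We consider three types of *spectral functions of size $n$*:

- (a) $F(V)=\sum_{j\le n}q_j\lambda_j(V)$, with $q$ as in Theorem 3.1;
- (b) $F(V)=\int W\phi_1\phi_k$, with $2\le k\le n$;
- (c) $F(V)=\int(V-V_*)\phi_1\phi_k=-\int(\nabla\phi_1\cdot\nabla\phi_k+V_*\phi_1\phi_k)$, with $2\le k\le n$.

Here $K$, the smooth function $W$ and the potential $V_*\in L^\infty$ are fixed. Types (b) and (c) are defined up to sign, which will not matter. After increasing $p_0$, each $F$ is holomorphic and bounded by $Q^{p_0}$ in the ball of Lemma 2.4. For type (c) this follows from the second expression.

Call a type *nondegenerate* if there is an integer $\nu$ with the following property. For every regular $(V,n,Q)$ and every $F$ of that type and of size $n$, there are $0\le i\le\nu$ and $m_1,\dots,m_i$ with $|m_l|\le Q^\nu$ such that
$$|D^iF(V)(e_{m_1},\dots,e_{m_i})|\ge Q^{-\nu}.\tag{12}$$

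**Proposition 3.3.** *For each nondegenerate type there is $\tau$ such that, almost surely, for some $c>0$, $|F(V_0+\xi)|\ge cn^{-\tau}$ for all $n$ and all $F$ of size $n$.*

*Proof.* Fix $n,Q,F$, and write $F_\mu$ for the derivative in (12) associated with a tuple $\mu$ of length at most $\nu$. We claim that, for $|m|\le Q^\nu$ and $0<\eta,\eta'\le1$,
$$\mathbf P\big((V,n,Q)\text{ regular},\ |F_\mu|<\eta,\ |F_{\mu,m}|\ge\eta'\big)\le Q^p\,\eta/\eta'^2.\tag{13}$$
Condition on all coefficients except $X_m$. Around each point of the resulting event, Cauchy's estimates bound the second derivative of $F_\mu$ in $X_m$ by some $B=Q^p$, on an interval of radius $1/B$. On the interval of radius $\eta'/(2B)$ the first derivative has modulus at least $\eta'/2$. The event therefore meets this interval in a set of length at most $4\eta/\eta'$. It is covered by at most $CB/\eta'$ such intervals, and the density of $X_m$ is at most $Q^p$. This proves (13).

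Set $\eta_\nu=Q^{-\nu}$ and $\eta_l=Q^{-p_2}\eta_{l+1}^2$ for $l<\nu$. Suppose that $(V,n,Q)$ is regular and $|F|<\eta_0$. By (12), there are a tuple $\mu$ of some length $l<\nu$ and an index $m$ such that $|F_\mu|<\eta_l$ and $|F_{\mu,m}|\ge\eta_{l+1}$. There are at most $Q^p$ choices of $(\mu,m)$. For $p_2$ large, (13) gives
$$\mathbf P\big((V,n,Q)\text{ regular},\ |F|<\eta_0\big)\le Q^{-2K-2}.$$
Here $\eta_0$ is a fixed negative power of $Q$.

Take $Q=n^{p_1}$. There are $O(n^{2K})$ functions of size $n$, so (11) and the Borel–Cantelli lemma give the result for large $n$. A function of size $n$ also has every larger size, which covers the remaining $n$. ∎

### 3.3 Rapidly oscillating perturbations

We prove nondegeneracy by contradiction. If a type is degenerate, then for every $\nu$ there are a regular $(V,n,Q)$ and a function $F$ for which all the inequalities (12) fail. We work with this sequence and omit the index $\nu$.

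Borrowing terminology from [14], call a sequence of numbers $x$

- *moderate* if, for some $p$, $|x|\le Q^p$ for all large $\nu$;
- *negligible* if, for every $s$, $|x|\le Q^{-s}$ for all large $\nu$.

For functions, these words refer to a specified norm. Since $Q\ge2$, constants are moderate. We shall repeatedly use the following observation. Suppose that, for every large $s$, $|x|$ is at most $Q^{p-s/2}$ plus a negligible term, with $p$ independent of $s$. Then $x$ is negligible.

Put $r_0=Q^{-p_0-2}$.

**Lemma 3.4.** *Let $i\ge0$ be fixed. If $A,B_1,\dots,B_i$ are real and moderate in $L^\infty$, and $\|A\|_*\le r_0$, then $D^iF(V+A)(B_1,\dots,B_i)$ is negligible.*

*Proof.* First let $A=0$. By Cauchy's estimates, $D^iF(V)$ is moderate as a multilinear form for $\|\cdot\|_*$. Replacing each $B_l$ by $(B_l)_L$, with $L=Q^s$, makes an error of at most $Q^{p-s/2}$. The resulting expression is a sum of moderately many terms. Each is a moderate multiple of a derivative that violates (12), so the sum is negligible.

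For general $A$, the function $t\mapsto D^iF(V+tA)(B_1,\dots,B_i)$ is holomorphic and moderate on $|t|\le Q$. Each of its Taylor coefficients at $0$ is negligible by the first case. At $t=1$, the remainder after $s$ terms is at most $Q^{p-s}$. ∎

Let $\mathcal S$ be the class of sequences $V'$ of smooth real potentials such that every $C^i$ norm of $V'$ is moderate and $\|V'-V\|_*\le\theta r_0$ for some constant $\theta<1$. It contains $V_L$ for $L=Q^s$ and $s$ large. Thus Lemma 3.4 lets us work with smooth potentials even though $V$ is only bounded.

For types (a) and (b), we associate with $V'$ a vector of functions $\Phi$ and a lower triangular matrix $\mathsf M$ such that
$$H_{V'}\Phi=\mathsf M\Phi .$$
For type (a), let $J=\{j:q_j\ne0\}$, $\Phi=(\phi_j)_{j\in J}$ and $\mathsf M=\operatorname{diag}(\lambda_j)_{j\in J}$. For type (b), put $b=F(V')$, $\psi_1=\mathcal G_1(W\phi_k)$, $\psi_k=\mathcal G_k(W\phi_1)$, and
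$$\Phi=\begin{pmatrix}\phi_1\\ \phi_k\\ \psi_1\\ \psi_k\end{pmatrix},\qquad
\mathsf M=\begin{pmatrix}\lambda_1&0&0&0\\0&\lambda_k&0&0\\-b&W&\lambda_1&0\\W&-b&0&\lambda_k\end{pmatrix}.$$
In this case (7) gives
$$Db(A)=-\int A\,(\phi_1\psi_1+\phi_k\psi_k).\tag{14}$$

Let $\mathsf S$ be a symmetric matrix, independent of $x$, whose entries are polynomials of bounded degree in the eigenvalues occurring in $\mathsf M$, with moderate coefficients. A dot denotes the bilinear scalar product of vectors.

**Lemma 3.5.** *If $\mathsf S\Phi\cdot\Phi$ is negligible in $L^1(\Omega)$ for every $V'\in\mathcal S$, then so is $\mathsf S\Phi\cdot\mathsf M\Phi$.*

*Proof.* Fix $V'\in\mathcal S$ and let $\rho$ be a fixed negative power of $Q$. Choose a real cutoff $g$, supported in $\Omega_{\rho/2}$ and equal to $1$ on $\Omega_\rho$, with moderate derivatives. By interior elliptic estimates, all derivatives of $\Phi$ are moderate on the support of $g$.

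Fix a coordinate $x_\alpha$. A dot above a symbol denotes its derivative with respect to the potential in the direction
$$A=g\,e^{iRx_\alpha},\qquad R\ge1.$$
The notation $O(R^{-5})$ means a bound $Q^pR^{-5}$ with $p$ independent of $R$. Integration by parts in (7) and (14) shows that $\dot{\mathsf M}$ and $\dot{\mathsf S}$ are $O(R^{-5})$. With $\mathcal L=H_{V'}-\mathsf M$, it follows that
$$\mathcal L\dot\Phi=-A\Phi+O(R^{-5})\quad\text{in }L^2.$$

We have $\mathcal L(e^{iRx_\alpha}f)=e^{iRx_\alpha}(R^2-2iR\partial_\alpha+\mathcal L)f$. Accordingly, define
$$Z_1=0,\qquad Z_2=-g\Phi,\qquad Z_{l+1}=2i\partial_\alpha Z_l-\mathcal LZ_{l-1},\qquad Z=e^{iRx_\alpha}\sum_{l=2}^6R^{-l}Z_l .$$
Then $\mathcal L(\dot\Phi-Z)=O(R^{-5})$. We claim that
$$\dot\Phi-Z=O(R^{-5})\quad\text{in }L^2.\tag{15}$$

Treat the components in order, using the triangular form of $\mathsf M$ and the inequality
$$\|f\|\le2Q\|(H_{V'}-\lambda_j)f\|+\Big|\int f\phi_j\Big|.$$
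Only the last integral remains to be estimated. The integral of any component of $Z$ against any component of $\Phi$ is $O(R^{-5})$, by integration by parts. For the eigenfunctions, $\int\dot\phi_j\phi_j=0$, which proves (15) for these components. For the other components, differentiating $\int\psi_j\phi_j=0$ gives $\int\dot\psi_j\phi_j=-\int\psi_j\dot\phi_j$. This is $O(R^{-5})$ by the case just proved. Hence (15) holds.

For $\Gamma=\mathsf S\Phi\cdot\Phi$ we conclude that
$$\tfrac12e^{-iRx_\alpha}\dot\Gamma=\sum_{l=2}^4R^{-l}\,\mathsf S\Phi\cdot Z_l+O(R^{-5})\quad\text{in }L^1.\tag{16}$$

If $R$ is moderate, then $\dot\Gamma$ is negligible. To see this, let $B$ be the real or imaginary part of $A$ and let $t=Q^{-s}$ with $s$ large. Then $V'+tB\in\mathcal S$, so $(\Gamma(V'+tB)-\Gamma(V'))/t$ is negligible. By Cauchy's estimates, it differs from $D\Gamma(B)$ by at most $Q^pt$.

Apply (16) with $R=Q^s,\ 2Q^s,\ 3Q^s$ and solve the resulting Vandermonde system. This bounds $\|\mathsf S\Phi\cdot Z_4\|_{L^1}$ by $Q^{p-s}$ plus a negligible term. Therefore $\mathsf S\Phi\cdot Z_4$ is negligible.

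On $\Omega_\rho$ we have $g=1$ and $\mathcal L\Phi=0$, so
$$Z_3=-2i\partial_\alpha\Phi,\qquad Z_4=4\partial_\alpha^2\Phi .$$
Summing over $\alpha$ shows that
$$\mathsf S\Phi\cdot\Delta\Phi=V'\Gamma-\mathsf S\Phi\cdot\mathsf M\Phi$$
is negligible in $L^1(\Omega_\rho)$. The same is then true of $\mathsf S\Phi\cdot\mathsf M\Phi$. By (8), its $L^1$ norm on $\Omega\setminus\Omega_\rho$ is at most $Q^p\rho^2$, with $p$ independent of $\rho$. Since $\rho$ was an arbitrary negative power of $Q$, the lemma follows. ∎

*Proof of Theorem 3.1.* By Proposition 3.3 it suffices to show that type (a) is nondegenerate. Suppose it is not, and put $\Gamma_i=\sum_{j\in J}q_j\lambda_j^i\phi_j^2$.

For $V'\in\mathcal S$ we have $DF(V')(B)=\int B\Gamma_0$. Lemma 3.4 with $B=\operatorname{sign}\Gamma_0$ shows that $\Gamma_0$ is negligible in $L^1$. Apply Lemma 3.5 successively with $\mathsf S=\operatorname{diag}(q_j\lambda_j^i)$. Then $\Gamma_1,\dots,\Gamma_{K-1}$ are negligible too.

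After integration, $\sum_{j\in J}q_j\lambda_j^i$ is negligible for $0\le i<K$. Taking linear combinations, we find that
$$q_j\prod_{l\in J\setminus\{j\}}(\lambda_j-\lambda_l)$$
is negligible for $j\in J$. But its modulus is at least $(2Q)^{-K}$, a contradiction. ∎

## 4 Almost sure fitness for control with respect to a single potential

Theorem 3.1 with $K=4$ gives (5). It remains to prove (6). We keep the language of Section 3.3 and begin with a lemma that allows division by the ground state.

**Lemma 4.1.** *Let $\|V'\|_\infty\le V_{\max}$ and let $h$ be moderate in $H^1_0$. If $\phi_1(V')h$ is negligible in $L^1$, then $h$ is negligible in $L^2$.*

*Proof.* By (8) and (9),
$$\|h\|_{L^1}\le C\rho^{-C}\|\phi_1h\|_{L^1}+C\rho\|h\|_{H^1}.$$
Taking $\rho=Q^{-s}$ shows that $h$ is negligible in $L^1$. Nash's inequality completes the proof. ∎

### 4.1 The pair $(V,W)$ is almost surely fit for control with respect to $V$

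**Theorem 4.2.** *Let $W$ be smooth near $\overline\Omega$ and satisfy (2). For every $V_0\in L^\infty(\Omega)$ and every admissible $\xi$, there is $\tau$ such that $(V_0+\xi,W)$ is almost surely $\tau$-fit for control.*

*Proof.* We show that type (b) is nondegenerate. Suppose it is not. By Lemma 3.4 and (14), for every $V'\in\mathcal S$ the number $b$ is negligible, and
$$\Gamma=\phi_1\psi_1+\phi_k\psi_k$$
is negligible in $L^1$. Write $\Gamma=\mathsf S\Phi\cdot\Phi$ with $\mathsf S$ constant and symmetric. Put $\omega=\lambda_k-\lambda_1$ and $h=\omega\psi_1-W\phi_k$. A direct calculation gives
$$\mathsf S\Phi\cdot\mathsf M\Phi-\lambda_k\Gamma=-\phi_1h-\tfrac b2(\phi_1^2+\phi_k^2).$$
By Lemma 3.5, $\phi_1h$ is negligible in $L^1$. Choose $V'=V_L\in\mathcal S$, so that $\|V'\|_\infty\le V_{\max}$. Lemma 4.1 shows that $h$ is negligible in $L^2$.

The function $f=W\phi_k$ belongs to the domain of $H_{V'}$, and $H_{V'}f$ is moderate in $L^2$. Moreover,
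$$(H_{V'}-\lambda_1)\psi_1=f-b\phi_1,\qquad\int f\,(H_{V'}-\lambda_k)f=\int|\nabla W|^2\phi_k^2 .$$
Consequently,
$$\int h\,(H_{V'}-\lambda_1)f=-\omega b^2-\int|\nabla W|^2\phi_k^2 ,$$
and so $\int|\nabla W|^2\phi_k^2$ is negligible.

On the other hand, the Sobolev and Hölder inequalities give $\int_E\phi_k^2\le C|E|^\gamma\|\phi_k\|_{H^1}^2$ for some $\gamma>0$ and every measurable $E\subset\Omega$. By (2), for a suitable fixed $s$, the set $\{|\nabla W|<Q^{-s}\}$ carries at most half of the mass of $\phi_k$. Hence $\int|\nabla W|^2\phi_k^2\ge Q^{-2s}/2$, a contradiction. Proposition 3.3 now gives (6). ∎

### 4.2 The pair $(V+u_0W,W)$ is almost surely fit for control with respect to $W$

**Theorem 4.3.** *Let $V_*,W_0\in L^\infty(\Omega)$, let $u_0\neq0$, and let $W=W_0+\xi$ with $\xi$ admissible. There is $\tau$ such that $(V_*+u_0W,W)$ is almost surely $\tau$-fit for control.*

*Proof.* The potential $V_*+u_0W$ is the sum of a fixed potential and the admissible potential $u_0\xi$. At this potential, a function of type (c) equals $u_0\int W\phi_1\phi_k$. It is thus enough to show that type (c) is nondegenerate. Suppose it is not, and let $V$ denote the sequence of Section 3.3.

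Let $g$ be smooth, with $0\le g\le2$ and moderate derivatives. Put $t=r_0/8$ and $R=Q^s$, with $s$ so large that $\|\nabla g\|_\infty\le R$. For $\theta\in\{0,\pi/2,\pi,3\pi/2\}$, set
$$\chi=\frac tR\,g\cos(Rx_1+\theta),\qquad V^\chi=V+\Delta\chi+|\nabla\chi|^2 .$$
Since $\|\nabla\chi\|_\infty\le3t$, we have $\|V^\chi-V\|_*\le6t+9t^2\le r_0$. By Lemma 3.4, $F(V)$ and $F(V^\chi)$ are negligible.

The normalized eigenfunctions of $H_{V^\chi}$ are $e^\chi f_j$, where
$$-\operatorname{div}(e^{2\chi}\nabla f_j)+e^{2\chi}Vf_j=\lambda_j(V^\chi)e^{2\chi}f_j,\qquad\int e^{2\chi}f_j^2=1.$$
The weight satisfies $\|e^{2\chi}-1\|_\infty\le C/R$. Hence, on the contours of Lemma 2.4, the operator $-\operatorname{div}(e^{2\chi}\nabla)+e^{2\chi}(V-z)$ differs from $H_V-z$ by $O(R^{-1})$ as a map from $H^1_0$ to $H^{-1}$. Here $O(R^{-1})$ means a bound $Q^p/R$ with $p$ independent of $s$. The same Neumann series argument gives, with a suitable choice of signs,
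$$f_j=\phi_j(V)+O(R^{-1})\quad\text{in }H^1,\qquad j=1,k.$$

Substitute $\nabla(e^\chi f_j)=e^\chi(\nabla f_j+f_j\nabla\chi)$ in the second expression for $F$. With $\phi_j=\phi_j(V)$, we get
$$\pm F(V^\chi)=F(V)-\int\nabla\chi\cdot\nabla(\phi_1\phi_k)-\int|\nabla\chi|^2\phi_1\phi_k+O(R^{-1}).$$
Sum over the four values of $\theta$. The terms linear in $\chi$ cancel, while
$$\sum_\theta|\nabla\chi|^2=2t^2\big(g^2+R^{-2}|\nabla g|^2\big).$$
Since $s$ is arbitrary and $1/t$ is moderate, $\int g^2\phi_1\phi_k$ is negligible.

Finally, take $g=(2+B_L)^{1/2}$, where $B=\operatorname{sign}(\phi_1\phi_k)$ and $L$ is a fixed power of $Q$. Orthogonality and Lemma 2.3 give
$$\Big|\int g^2\phi_1\phi_k-\|\phi_1\phi_k\|_{L^1}\Big|\le Q^pL^{-1/2},$$
with $p$ independent of $L$. Thus $\phi_1\phi_k$ is negligible in $L^1$. By Lemma 4.1, $\phi_k$ is negligible in $L^2$, contradicting $\|\phi_k\|=1$. ∎

Theorem 1.1 follows from Theorem 2.2 with $u_0=\delta/2$. In case (i), apply Theorem 4.2 with $V_0+u_0W$ in place of $V_0$. In case (ii), apply Theorem 4.3.

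## 5 Fitness for control implies controllability in polynomial time

We now prove Theorem 2.2. In this section the exponents $p$ depend only on $\tau$ and $d$, while the constants $c,C$ may depend on the system. Inequalities (5) and (6) are used for
$$H=H_{V+u_0W}.$$
In Sections 5.1–5.3, the symbols $\lambda_j,\phi_j,\mathcal E_N,P_N$ refer to $H$. We may assume $\lambda_1=0$, since an additive constant only changes the phase of the target. Write $v=u-u_0$ and $\delta_0=\min(u_0,\delta-u_0)$.

### 5.1 Analytic pulses

Let $W(t)=e^{itH}We^{-itH}$. For $v\in L^1(\mathbf R;\mathbf C)$, let $S_v(t,s)$ be the propagator of $i\partial_t\psi=v(t)W(t)\psi$, and put $S(v)=S_v(+\infty,-\infty)$. By the Dyson series, $S(v)$ is an entire function of $v\in L^1$. Differentiating $\|\psi\|^2$ gives
$$\|S_v(t,s)\|\le\exp\big(\|W\|_\infty\|\operatorname{Im}v\|_{L^1}\big).\tag{17}$$

For real $y$ we have $e^{iyH}S(v)e^{-iyH}=S(v(\cdot-y))$. If $y\mapsto v(\cdot-y)$ extends to an entire $L^1$-valued function, analytic continuation of the matrix elements gives
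$$e^{aH}S(v)e^{-aH}=S(v(\cdot+ia)).\tag{18}$$
For $0<a\le1$ we use the norms
$$|z|_a=\|e^{aH}z\|,\qquad[B]_a=\|e^{aH}Be^{-aH}\|.$$
The first is applied to vectors and to linear maps defined on $\mathcal E_N$. The second is applied to operators on $L^2$.

Let $z=\sum_{k=2}^Mz_k\phi_k$, let $b_k=\int W\phi_1\phi_k$, and write $f^*=\langle f,\cdot\rangle$. Define
$$X(z)=z\phi_1^*+\phi_1z^* ,$$
so that $[X(z)]_a\le|z|_a$. The *pulse* with parameter $z$, center $t_0$ and width $\sigma\ge1$ is the real control
$$v(t)=h(t)\sum_{k=2}^M\frac{z_ke^{-i\lambda_kt}+\bar z_ke^{i\lambda_kt}}{b_k},\qquad h(t)=\frac{e^{-(t-t_0)^2/\sigma^2}}{\sigma\sqrt\pi}.$$
For $0\le y\le a$, the function $h_y=h(\cdot+iy)$ satisfies
$$\int h_y=1,\qquad\|h_y\|_{L^1}\le e,\qquad\|h_y\|_\infty+\|h_y'\|_{L^1}\le C/\sigma.$$
By (6),
$$|v(t+iy)|\le CM^p|z|_a\,|h_y(t)|.\tag{19}$$

**Lemma 5.1.** *If $|z|_a\le9$ and $\|W\|_\infty\|\operatorname{Im}v(\cdot+ia)\|_{L^1}\le1$, then*
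$$\big[(S(v)-e^{-iX(z)})P_M\big]_a\le CM^p/\sigma,$$
*uniformly in $t_0$ and $a$.*

*Proof.* Put $w=v(\cdot+ia)$ and $X_a=e^{aH}X(z)e^{-aH}$. By (18), we must estimate $(S(w)-e^{-iX_a})P_M$.

For $m\le M$, the $(l,m)$ entry of $w(t)W(t)$ is $h_a(t)$ times a sum of exponentials with frequencies $\lambda_l-\lambda_m\mp\lambda_k$. By (5), such a frequency vanishes only for $(l,m)=(k,1)$ with the upper sign, or $(l,m)=(1,k)$ with the lower sign. These terms add up to $h_aX_a$.

All other frequencies have modulus at least $cM^{-p}$. This is clear if $\lambda_l>2\lambda_M+1$. Otherwise $l\le CM$ by (3), and (5) applies. Integrating these exponentials term by term, and using $\|W\phi_m\|\le\|W\|_\infty$, we obtain
$$\big(w(t)W(t)-h_a(t)X_a\big)P_M=h_a(t)\,\mathcal Y'(t),\qquad\sup_t\|\mathcal Y(t)\|\le CM^p .$$

The operators $\mathcal R(t)=\exp\big(-iX_a\int_{-\infty}^th_a\big)$ are uniformly bounded and preserve $\mathcal E_M$. Duhamel's formula gives
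$$(S(w)-e^{-iX_a})P_M=-i\int_{\mathbf R}S_w(+\infty,t)\,h_a(t)\,\mathcal Y'(t)\,\mathcal R(t)P_M\,dt.$$
Integrate by parts. The boundary terms vanish and $S_w$ is bounded by (17). By (19), the result is at most
$$CM^p\int\big(|h_a'|+|h_aw|+|h_a|^2\big)\le CM^p/\sigma .\qquad∎$$

### 5.2 Exact correction of finitely many levels

**Proposition 5.2.** *Let $N\ge2$, $0<\varepsilon<1/3$, and $T\ge C(N\log(1/\varepsilon))^p$. For every unitary map $G$ of $\mathcal E_N$, there is a control $v:[0,T]\to[-\delta_0,\delta_0]$ such that $\|(\mathbf U_{u_0+v}(T)-G)|_{\mathcal E_N}\|\le\varepsilon$.*

*Proof.* **Step 1: an ideal circuit.** Call $e^{-iX(\zeta\phi_k)}$ a *gate* if $2\le k\le N+1$ and $|\zeta|\le\pi$. By the Euler decomposition, three gates give any element of $SU(2)$ on $\operatorname{span}(\phi_1,\phi_k)$. Conjugation by one more gate gives $SU(2)$ on any coordinate plane. By Givens elimination, every element of $SU(\mathcal E_{N+1})$ is therefore a product of at most $CN^2$ gates. We extend such elements by the identity on $\mathcal E_{N+1}^\perp$.

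Extend $e^{iTH}G$ to an element $\widetilde G\in SU(\mathcal E_{N+1})$ by choosing a phase on $\phi_{N+1}$. For $j\le N$, put
$$f_j=\phi_j,\qquad f_{N+j}=(\phi_j+\phi_{N+1})/\sqrt2,$$
and choose $F_i\in SU(\mathcal E_{N+1})$ with $F_if_i=\phi_1$ for $1\le i\le2N$.

Let $M\ge N+1$, to be fixed below, and let $\iota:\mathcal E_N\to L^2$ be the inclusion. Denote by $\mathfrak Y$ the real vector space of linear maps $Y:\mathcal E_N\to\mathcal E_M$ such that $P_NY$ is anti-Hermitian. For $Y\in\mathfrak Y$ and $j\le N$, define
$$w_j=\sum_{l>j}Y_{lj}\phi_l,\qquad w_{N+j}=\frac{Y_{jj}}{\sqrt2}(\phi_j-\phi_{N+1}).$$
Then $w_i\perp f_i$. Put $K_i=w_if_i^*-f_iw_i^*$ and $z^{(i)}=\sqrt{-1}\,F_iw_i$. We have
$$\sum_{i=1}^{2N}K_i\,\iota=Y,\qquad F_i^{-1}e^{-\sqrt{-1}\,X(z^{(i)})}F_i=e^{K_i}.\tag{20}$$
Indeed, $K_1,\dots,K_N$ produce the off-diagonal entries of $Y$, and $K_{N+j}=Y_{jj}(\phi_j\phi_j^*-\phi_{N+1}\phi_{N+1}^*)$.

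Consider
$$\Psi_0(Y)=\widetilde G\,e^{K_{2N}}\cdots e^{K_1}.$$
By (20), it is a product of $n\le CN^3$ factors of the form $e^{-iX(z)}$. Of these, $2N$ are *corrections*, with parameters $z^{(i)}$ depending linearly on $Y$. The others are gates independent of $Y$. Inserting identity gates, we may assume that $n$ depends only on $N$.

Associate with the $l$-th factor, in order of application, the pulse $v_l$ with the same parameter, width $\sigma$ and center $(l-\frac12)T/n$. Put
$$\Psi(Y)=S(v_n)\cdots S(v_1).$$
This operator is unitary, because the pulses are real.

**Step 2: choice of parameters.** Suppose that $a\lambda_{N+1}\le1$. A gate pulse is real on the real axis and has a single frequency $\lambda_k\le\lambda_{N+1}$. Hence
$$\|\operatorname{Im}v(\cdot+ia)\|_{L^1}\le a\sup_{0\le y\le a}\|v'(\cdot+iy)\|_{L^1}\le CaN^p ,$$
independently of $M$ and $\sigma$. We can therefore fix $a=cN^{-p}$ so that $a\lambda_{N+1}\le1/n$ and every gate pulse satisfies
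$$\|W\|_\infty\|\operatorname{Im}v(\cdot+ia)\|_{L^1}\le1/n.\tag{21}$$

Next, let $M\ge N+1$ be the least integer such that $a\lambda_M\ge\log(8/\varepsilon)$. By (3),
$$M\le C\big(N\log(1/\varepsilon)\big)^p.\tag{22}$$

Every $F\in SU(\mathcal E_{N+1})$ satisfies $[F]_a\le e^{1/n}$. It follows that $|z^{(i)}|_a+[K_i]_a\le C|Y|_a$. Choose $r=cM^{-p}\le1/4$ so small that, for $|Y|_a\le r$, the following hold:

- $|z^{(i)}|_a\le1/n$ and the correction pulses satisfy (21), which is possible by (19);
- $|\widetilde G^{-1}\Psi_0(Y)\iota-\iota-Y|_a\le CN^2r^2\le r/8$, which follows by expanding the exponentials and using (20).

By (17), (18) and (21), every factor of $\Psi(Y)$ has $[\,\cdot\,]_a$ norm at most $e^{1/n}$. So does every factor of $\Psi_0(Y)$, and the latter factors preserve $\mathcal E_M$. Write $\Psi-\Psi_0$ as a telescoping sum, with the ideal factors acting first. Lemma 5.1 gives
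$$|\widetilde G^{-1}(\Psi(Y)-\Psi_0(Y))\iota|_a\le CnM^p/\sigma .$$
Fix $\sigma=CM^p$ so large that this is at most $r/8$ and that all pulses are bounded by $\delta_0$ on the real axis. Then
$$\Xi(Y):=\widetilde G^{-1}\Psi(Y)\iota-\iota-Y\quad\text{satisfies}\quad|\Xi(Y)|_a\le r/4\quad\text{for }|Y|_a\le r.\tag{23}$$

**Step 3: the fixed point.** For $B:\mathcal E_N\to L^2$, let $\Pi B\in\mathfrak Y$ be the sum of $(P_M-P_N)B$ and the anti-Hermitian part of $P_NB$. Then $\Pi$ is the identity on $\mathfrak Y$, and $|\Pi B|_a\le(1+e)|B|_a$.

By (23), the continuous map $Y\mapsto-\Pi\,\Xi(Y)$ sends the ball $\{|Y|_a\le r\}$ of $\mathfrak Y$ into itself. Brouwer's theorem gives a fixed point $Y$. For this $Y$, the error $D=\widetilde G^{-1}\Psi(Y)\iota-\iota$ satisfies
$$\Pi D=0,\qquad|D|_a\le1/2 .$$
Thus $(P_M-P_N)D=0$, the map $P_ND$ is Hermitian, and
$$\|(1-P_M)D\|\le e^{-a\lambda_M}\le\varepsilon/8.$$
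Since $\iota+D$ is an isometry,
$$(1+P_ND)^2=1-D^*(1-P_M)D .$$
The operator $1+P_ND$ is positive, so $\|P_ND\|\le(\varepsilon/8)^2$. We conclude that $\|D\|\le\varepsilon/4$.

**Step 4: truncation.** Restrict $v_l$ to $[(l-1)T/n,\,lT/n)$ and let $v$ be the concatenation of these restrictions. Then $|v|\le\delta_0$. By (4) and (19),
$$\|S(v)-\Psi(Y)\|\le CnM^p\exp\big(-T^2/(2n\sigma)^2\big).$$
By (22), this is at most $\varepsilon/2$ once $T\ge C(N\log(1/\varepsilon))^p$. Finally, $\mathbf U_{u_0+v}(T)=e^{-iTH}S(v)$ and $e^{-iTH}\widetilde G\iota=G$. ∎

### 5.3 Return to the uncontrolled eigenbasis

*Proof of Theorem 2.2.* Let $H^0=H-u_0W$, and let $\mathcal E_N^0$ be the span of its first $N$ eigenfunctions. We switch on the constant control $u_0$ using the entire profile
$$w(t)=\tfrac{u_0}{2}(1+\operatorname{erf}t)\in(0,u_0).$$
Writing $\mathbf U_w(t,s)$ for the propagator of $H^0+w(t)W$, put
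$$\Theta(w)=\lim_{t\to+\infty}e^{itH}\,\mathbf U_w(t,-t)\,e^{itH^0}.$$
This is a product of two operators of the form $S(\cdot)$, one for $H^0$ on $t<0$ and one for $H$ on $t>0$. It is therefore entire under complex $L^1$ perturbations of $w$ and obeys the bound (17).

For real $y$, we have $e^{iyH}\Theta(w)e^{-iyH^0}=\Theta(w(\cdot-y))$. As in (18), we deduce
$$\|e^{H}\Theta(w)e^{-H^0}\|=\|\Theta(w(\cdot+i))\|\le C .$$
Truncating the profile at $\pm T_1$ changes $\Theta$ by at most $Ce^{-T_1^2}$. By (3), we can thus choose $N\le N'\le C(N\log(1/\varepsilon))^p$ and $T_1\le C\sqrt{\log(1/\varepsilon)}$ so that $\mathbf U_{\rm on}=\mathbf U_w(T_1,-T_1)$ satisfies
$$\|(1-P_{N'})\mathbf U_{\rm on}|_{\mathcal E_N^0}\|\le\varepsilon/10 .$$
Let $\mathbf U_{\rm off}$ be the propagator of the reversed profile. Since the potentials are real, $\mathbf U_{\rm off}^{-1}$ is the complex conjugate of $\mathbf U_{\rm on}$. It satisfies the same estimate, because the eigenbases are real.

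Let $G$ be a unitary map of $\mathcal E_N^0$, and consider the isometries $J_0=\mathbf U_{\rm on}|_{\mathcal E_N^0}$ and $J_1=\mathbf U_{\rm off}^{-1}G$. By polar decomposition of $P_{N'}J_i$, each $J_i$ is within $\varepsilon/5$ of an isometry $\tilde J_i:\mathcal E_N^0\to\mathcal E_{N'}$. Choose a unitary map $G'$ of $\mathcal E_{N'}$ with $G'\tilde J_0=\tilde J_1$.

Switch on, apply Proposition 5.2 to $G'$ with precision $\varepsilon/2$ in time $T-4T_1$, and switch off. The control takes values in $[0,\delta]$ and the total error is at most $9\varepsilon/10$. By (4), it can be replaced by a piecewise constant control. ∎

### 5.4 States, density matrices and a lower bound

We return to the eigenbasis of $H_V$.

**Corollary 5.3.** *In either case of Theorem 1.1 there is $\kappa'$ such that, almost surely, the following holds for some $C$. Let $E\ge1$, $0<\varepsilon<1/3$ and $T\ge C(E/\varepsilon)^{\kappa'}$.*

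1. *Any two unit vectors of $H^1_0(\Omega)$ with squared $H^1$ norm at most $E$ can be connected in time $T$, with $L^2$ error at most $\varepsilon$.*
2. *Any two unitarily equivalent density matrices with $\operatorname{tr}((1-\Delta)\rho_i)\le E$ can be connected in time $T$, with error at most $\varepsilon$ in operator norm.*

*Proof.* Write $\rho_i=\sum_j\pi_jf_j^i(f_j^i)^*$, $i=0,1$, with the same eigenvalues $\pi_j$. The vectors $f_j^i$ with $\pi_j\ge\varepsilon$ are the columns of an isometry $J_i$, and the sum of their squared $H^1$ norms is at most $E/\varepsilon$. By (3),
$$\|(1-P_N)J_i\|^2\le CN^{-2/d}E/\varepsilon\le\varepsilon^2$$
for some $N\le C(E/\varepsilon^3)^{d/2}$. Polar decomposition and Theorem 1.1 give a control with $\|\mathbf U_u(T)J_0-J_1\|\le5\varepsilon$. Hence $\|\mathbf U_u(T)\rho_0\mathbf U_u(T)^*-\rho_1\|\le12\varepsilon$. The case of a single column gives the first assertion. Rescale $\varepsilon$. ∎

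**Proposition 5.4.** *Let $W$ be Lipschitz. If a piecewise constant control with values in $[0,\delta]$ satisfies $\|\mathbf U_u(T)\phi_1-\phi_N\|\le1/3$, then $\delta T\ge cN^{1/d}-C$.*

*Proof.* Along the trajectory, the energy $\mathsf e(t)=\langle\psi,(H_V+\|V\|_\infty)\psi\rangle$ satisfies
$$|\mathsf e'|\le2\delta\|\nabla W\|_\infty\|\nabla\psi\|\le2\delta\|\nabla W\|_\infty\sqrt{\mathsf e}.$$
Thus $\sqrt{\mathsf e(T)}\le C+C\delta T$. On the other hand, $|\langle\phi_N,\psi(T)\rangle|\ge2/3$, so $\mathsf e(T)\ge cN^{2/d}$ by (3). ∎

## 6 Conclusion

For almost every choice of one potential, a single weak field performs any unitary operation on $N$ levels in a time polynomial in $N$ and in the number of correct digits. For Lipschitz $W$, no bound smaller than every power of $N$ is possible.

Three limitations remain. First, the exponent $\kappa$ comes from an argument by contradiction and we have not computed it. Second, the random coefficients must have polynomial size at all frequencies, so the result covers every finite smoothness but not $C^\infty$ or analytic randomizations. Third, when $W$ is fixed we require smoothness and (2), whereas the qualitative theorem of [22] allows any non-constant absolutely continuous $W$. Removing (2) for smooth $W$ would require polynomial lower bounds for the mass of eigenfunctions on the support of $\nabla W$. We have also not treated confining potentials on $\mathbf R^d$.

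## References

[1] A. Agrachev, A. Sarychev, Navier–Stokes equations: controllability by means of low modes forcing, *J. Math. Fluid Mech.* 7 (2005).

[2] J. H. Albert, Genericity of simple eigenvalues for elliptic PDE's, *Proc. Amer. Math. Soc.* 48 (1975).

[3] J. M. Ball, J. E. Marsden, M. Slemrod, Controllability for distributed bilinear systems, *SIAM J. Control Optim.* 20 (1982).

[4] D. Bambusi, B. Grébert, Birkhoff normal form for partial differential equations with tame modulus, *Duke Math. J.* 135 (2006).

[5] K. Beauchard, C. Laurent, Local controllability of 1D linear and nonlinear Schrödinger equations with bilinear control, *J. Math. Pures Appl.* 94 (2010).

[6] K. Beauchard, E. Pozzoli, Small-time approximate controllability of bilinear Schrödinger equations and diffeomorphisms, arXiv:2410.02383.

[7] J. Bernier, B. Grébert, Birkhoff normal forms for Hamiltonian PDEs in their energy space, arXiv:2102.09852.

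[8] U. Boscain, M. Caponigro, T. Chambrion, M. Sigalotti, A weak spectral condition for the controllability of the bilinear Schrödinger equation with application to the control of a rotating planar molecule, *Comm. Math. Phys.* 311 (2012).

[9] U. Boscain, T. Chambrion, M. Sigalotti, On some open questions in bilinear quantum control, arXiv:1304.7181.

[10] M. Caponigro, M. Sigalotti, Exact controllability in projections of the bilinear Schrödinger equation, *SIAM J. Control Optim.* 56 (2018).

[11] T. Chambrion, Periodic excitations of bilinear quantum systems, *Automatica* 48 (2012).

[12] T. Chambrion, P. Mason, M. Sigalotti, U. Boscain, Controllability of the discrete-spectrum Schrödinger equation driven by an external field, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 26 (2009).

[13] T. Chambrion, C. Mendico, Minimal control time of large generic quantum systems at critical spectral growth, arXiv:2611.14091.

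[14] J.-F. Colombeau, *New Generalized Functions and Multiplication of Distributions*, North-Holland, 1984.

[15] A. Dietlein, A. Elgart, Level spacing and Poisson statistics for continuum random Schrödinger operators, arXiv:1712.03925.

[16] A. Duca, Controllability of bilinear quantum systems in explicit times via explicit control fields, arXiv:1705.03564.

[17] D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.

[18] D. Henry, *Perturbation of the Boundary in Boundary-Value Problems of Partial Differential Equations*, Cambridge University Press, 2005.

[19] B. R. Hunt, T. Sauer, J. A. Yorke, Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces, *Bull. Amer. Math. Soc.* 27 (1992).

[20] A. Joye, C.-E. Pfister, Exponentially small adiabatic invariant for the Schrödinger equation, *Comm. Math. Phys.* 140 (1991).

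[21] T. Kato, *Perturbation Theory for Linear Operators*, Springer, 1966.

[22] P. Mason, M. Sigalotti, Generic controllability properties for the bilinear Schrödinger equation, arXiv:0911.5650.

[23] V. Nersesyan, Growth of Sobolev norms and controllability of the Schrödinger equation, *Comm. Math. Phys.* 290 (2009).

[24] V. Nersesyan, Global approximate controllability for Schrödinger equation in higher Sobolev norms and applications, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 27 (2010).

[25] D. Rudolph, A. Motamedi, D. Sambrani, H. R. Naeij, U. Chabaud, S. Gharibian, S. Mehraban, A physical and universal model of bosonic computations with Solovay–Kitaev theorem, arXiv:2609.40226.
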